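\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\ind}{\mathop{\ooalign{\hidewidth$\mid$\hidewidth\cr\lower.7ex\hbox{$\smile$}}}\nolimits}
\newcommand{\nind}{\mathop{\ooalign{\hidewidth$\nmid$\hidewidth\cr\lower.7ex\hbox{$\smile$}}}\nolimits}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}

\title{On Stable Forking in Finite Rank}
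\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the stable forking conjecture fails in finite rank. We construct an $\omega$-categorical supersimple theory of SU-rank $1$ in which forking dependence between a type of rank $3$ and a type of rank $27$ has the order property. By a theorem of Brower, the number $3$ cannot be lowered. The theory comes from an amalgamation construction whose predimension is not submodular, and we prove that it is simple by computing Kim-independence.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The work of Kim \cite{Kim98} and of Kim and Pillay \cite{KP97} showed that forking behaves in simple theories much as it does in stable ones. In the motivating examples, such as the random graph and pseudofinite fields, there is a visible reason for this: forking is governed by a stable part of the structure, and the instability is noise which forking does not detect. In 1996, Hart, Kim and Pillay conjectured that something of the kind always happens (see \cite{Kim01}, \cite{KP01}). Their \emph{stable forking conjecture} asserts that if, in a simple theory, $\tp(a/B)$ forks over $A \subseteq B$, then $\tp(a/B)$ contains a formula $\psi(x,b)$ which forks over $A$ and for which $\psi(x,y)$ is stable.

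The evidence for the conjecture came mostly from theories with a tame geometry or of small rank. Kim proved it for one-based theories which eliminate hyperimaginaries \cite{Kim01}, and Palac\'in and Wagner proved it for $\omega$-categorical supersimple theories which are CM-trivial \cite{PW13}. The second result covers the $\omega$-categorical supersimple structures obtained by Hrushovski's method from a standard predimension. Peretz showed that forking over a fixed base between two types of SU-rank $2$ is stable in any $\omega$-categorical supersimple theory \cite{Per06}. Brower then removed the hypothesis of $\omega$-categoricity and allowed one of the two types to have any finite rank \cite{Bro12}.

Freitag and Mutchnik recently refuted the conjecture, using a vector space over a division ring whose commutation relations encode a random graph \cite{FM26}. Their theory has infinite rank and is not $\omega$-categorical. They explain that they looked in infinite rank because of the restrictions on a finite rank counterexample found by Mutchnik \cite{Mut26}. That paper singles out the stability of the forking relation in supersimple theories of finite rank as a core case of the conjecture and reduces it, in each rank, to finitely many pregeometries. It leaves the case open, even for $\omega$-categorical theories.

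Here we settle this case negatively. We construct an $\omega$-categorical supersimple theory of SU-rank $1$ in which the relation $x \nind y$ has the order property, where $x$ is a tuple of length $3$ and $y$ is a tuple of length $27$. Stable forking fails in this theory over the empty set, and it also fails for a type over a model which forks over an elementary submodel. It follows that Brower's theorem is sharp, since it does not extend from rank $2$ to rank $3$, and that CM-triviality cannot be dropped from the theorem of Palac\'in and Wagner.

Our construction has a parallel in the idea behind the theory of Kim-independence, due to Kaplan and Ramsey \cite{KR20}: independence should be measured along generic sequences, and a formula may behave quite differently along other sequences. We build a geometry of points, curves and surfaces. At the generic scale, lying on a surface lowers the dimension of a point from $3$ to $2$. Among the points and surfaces attached to a single curve, the same relation is a random bipartite graph and costs nothing. Forking over the empty set sees only the generic cost, and so it inherits the order property from the random graph. To prove simplicity, we identify Kim-independence using the criterion of \cite{KR20} and then apply the characterization of simplicity by base monotonicity from the same paper.

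The outer frame of the construction, with a function bounding the size of a set in terms of its dimension, is Hrushovski's \cite{Hru97} (see also \cite{Eva02}, \cite{Wag00}). The picture of points, curves and surfaces is borrowed from the free pseudospace of Baudisch and Pillay \cite{BP00}, although our incidence is not transitive, and our confined sets are adapted from Hall's work on free projective planes \cite{Hal43}. The new ingredient is a term in the predimension which refunds the cost of an incidence once for every curve attached to both of its ends. This term destroys submodularity, and the main work is to recover it on a large enough family of sets.

In Section \ref{configsection}, we define the predimension and the family of \emph{full} sets, and in Section \ref{submodsection}, we prove submodularity for full sets. In Section \ref{amalgsection}, we prove an amalgamation theorem and build the generic model. In Section \ref{kimsection}, we compute Kim-independence and deduce simplicity. In Section \ref{opsection}, we pass to a definable set of rank $1$ and exhibit the order property. The results are collected in Section \ref{mainsection}.

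\section{Configurations}\label{configsection}

\subsection{A predimension}

We work with graphs whose vertices come in four kinds. They are viewed as structures in a language with four unary predicates and one binary relation. Subsets always carry the induced structure, and we often write $AB$ for $A \cup B$.

\begin{defn}
A \emph{configuration} is a graph whose vertices are divided into \emph{coordinates}, \emph{points}, \emph{curves} and \emph{surfaces}, and all of whose edges are of the five kinds listed below. Each vertex has a \emph{weight} and each edge has a \emph{cost}.
\[
\begin{array}{lr@{\qquad\qquad}lr}
\text{vertex} & \text{weight} & \text{edge} & \text{cost} \\ \hline
\text{coordinate} & 1 & \text{coordinate--point} & 1 \\
\text{point} & 3 & \text{coordinate--surface} & 1 \\
\text{curve} & 28 & \text{point--surface} & 1 \\
\text{surface} & 27 & \text{point--curve} & 2 \\
 & & \text{curve--surface} & 26
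\end{array}
\]
A \emph{flag} is a triple $(p,c,s)$ consisting of a point, a curve and a surface which are pairwise adjacent. For a finite configuration $A$, put
\[
\delta(A) = \sum_{v \text{ a vertex of } A} \operatorname{weight}(v) \; - \sum_{e \text{ an edge of } A} \operatorname{cost}(e) \; + \; \#\{\text{flags of } A\}.
\]
\end{defn}

\begin{rem}
Suppose a point $p$ and a surface $s$ are both adjacent to a curve $c$. Then $\delta(ps)$ is $29$ if $p$ and $s$ are adjacent and $30$ if they are not, while $\delta(pcs) = 30$ in both cases. This will be the source of the order property. It also shows why $\delta$ is not submodular: if $(p,c,s)$ and $(p,c',s)$ are distinct flags, then $\delta(pscc') + \delta(cc') = \delta(pcc') + \delta(scc') + 1$. Coordinates play no role until Section \ref{opsection}, where they supply a set of rank $1$.
\end{rem}

\subsection{Full sets}

\begin{defn}
Suppose $D$ is a configuration and $A \subseteq D$.
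\begin{enumerate}
\item A finite non-empty set $W \subseteq D \setminus A$ of curves and surfaces is \emph{confined over} $A$ if every curve in $W$ is adjacent to at least two surfaces of $A \cup W$, and every surface in $W$ is adjacent to at least three curves of $A \cup W$.
\item $A$ is \emph{full} in $D$ if the following hold.
\begin{enumerate}[(F1)]
\item No point of $D \setminus A$ is adjacent to two or more curves of $A$.
\item No curve of $D \setminus A$ is adjacent to $14$ or more points of $A$.
\item No subset of $D$ is confined over $A$.
\end{enumerate}
\end{enumerate}
\end{defn}

\begin{lem}\label{full}
Suppose $D$ is a configuration.
\begin{enumerate}
\item If $A$ is full in $D$ and $B \subseteq D$, then $A \cap B$ is full in $B$.
\item If $A$ is full in $B$ and $B$ is full in $D$, then $A$ is full in $D$.
\item If $D$ is finite, then every $X \subseteq D$ is contained in a least full set $\langle X \rangle$. It is obtained from $X$ by repeatedly adding a point which violates \emph{(F1)}, a curve which violates \emph{(F2)}, or a confined set which violates \emph{(F3)}.
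\end{enumerate}
\end{lem}

\begin{proof}
Observe that if $W$ is confined over $X$ and $X \subseteq Y$, then $W \setminus Y$ is either empty or confined over $Y$. Hence, if $Y$ is full in $D$ and $X \subseteq Y$, then any point, curve or confined set which witnesses that $X$ is not full in $D$ is contained in $Y$. This gives (2). It also shows that the process in (3) never leaves a full set containing $X$, and that process terminates in a full set. For (1), a witness that $A \cap B$ is not full in $B$ is disjoint from $A$, so it also witnesses that $A$ is not full in $D$.
\end{proof}

\begin{defn}
A finite configuration $D$ is \emph{admissible} if the following hold.
\begin{enumerate}[({A}1)]
\item Every clique of $D$, including $\emptyset$, is full in $D$.
\item There are no points $p \neq p'$, curves $c \neq c'$ and surface $s$ such that $(p,c,s)$, $(p,c',s)$, $(p',c,s)$ and $(p',c',s)$ are all flags.
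\end{enumerate}
\end{defn}

A clique satisfies (F1) and (F2) automatically, and (F3) involves only curves and surfaces. So it is enough to check (A1) for $\emptyset$, for single vertices and for edges. By Lemma \ref{full}(1), subsets of admissible configurations are admissible.

\begin{lem}\label{order}
Suppose $D$ is admissible and $A$ is full in $D$. There is a linear order $<_{A}$ on the curves and surfaces of $D$ such that:
\begin{enumerate}
\item the curves and surfaces of $A$ form an initial segment;
\item every curve is adjacent to at most one earlier surface;
\item every surface is adjacent to at most two earlier curves.
\end{enumerate}
\end{lem}

\begin{proof}
We build the order from the top down. Let $W$ be the set of curves and surfaces outside $A$ which have not yet been placed. If $W \neq \emptyset$, then, as $W$ is not confined over $A$, it contains a curve adjacent to at most one surface of $A \cup W$ or a surface adjacent to at most two curves of $A \cup W$. Place such a vertex above all the remaining ones. When only the vertices of $A$ are left, continue in the same way, using that no set is confined over $\emptyset$.
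\end{proof}

\section{Submodularity}\label{submodsection}

Everything that follows rests on the next proposition. Its proof is a counting argument, and the weights were chosen to make that argument work.

\begin{prop}[Submodularity]\label{submod}
Suppose $D$ is admissible and $A,B$ are full in $D$. Then
\[
\delta(\langle AB \rangle) \leq \delta(A) + \delta(B) - \delta(A \cap B).
\]
If equality holds, then:
\begin{enumerate}
\item no edge between $A \setminus B$ and $B \setminus A$ has a curve as an endpoint;
\item no subset of $D$ is confined over $AB$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G = \langle AB \rangle$ and fix a sequence of steps producing $G$ from $AB$, as in Lemma \ref{full}(3). Call the vertices of $G \setminus AB$ \emph{new}. No coordinate is new. A new point $p$ was added because it was adjacent to two curves that were already present. Fix two such curves, and call the edges joining them to $p$ the \emph{founding} edges of $p$. Call an edge or a flag of $G$ \emph{fresh} if it is contained neither in $A$ nor in $B$. Then $\delta(A) + \delta(B) - \delta(A \cap B) - \delta(G)$ equals
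\[
\sum_{e \text{ fresh}} \operatorname{cost}(e) \; - \sum_{v \text{ new}} \operatorname{weight}(v) \; - \; \#\{\text{fresh flags}\}.
\]
Place on each fresh edge as many tokens as its cost. We will use these to pay one token for each fresh flag and $\operatorname{weight}(v)$ tokens for each new vertex $v$. Of the two tokens on a fresh point--curve edge, call one the \emph{flag token} and the other the \emph{spare token}. Divide the $26$ tokens on a fresh curve--surface edge into
\[
\text{a \emph{flag fund} of } 2, \qquad \text{a \emph{surface fund} of } 9, \qquad \text{a \emph{curve fund} of } 14,
\]
and one token which will never be spent. Fix orders $<_{A}$ and $<_{B}$ as in Lemma \ref{order}.

\medskip
\textbf{Step 1}: Fresh flags whose point $p$ is not in $A \cap B$.

We describe the payments when $p \notin B$, using $<_{A}$. When $p \in B \setminus A$, we do the same with the roles of $A$ and $B$ exchanged. The \emph{top} of a flag $(p,c,s)$ is the later of $c$ and $s$. The edge from $p$ to the top of a fresh flag is fresh. This is clear if $p$ is new. If $p \in A$, it holds because the top lies outside $A$, as otherwise the whole flag would be in $A$.

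A curve $c$ is the top of at most one flag at $p$. If that flag is fresh, pay for it with the flag token on $pc$. A surface $s$ is the top of at most two flags at $p$. If one of them is fresh, pay for it with the token on $ps$.

Suppose $s$ is the top of two fresh flags $(p,c,s)$ and $(p,c',s)$. We claim that one of the edges $cs$ and $c's$ is fresh. If $s$ were in $A$, then $c,c' \in A$, hence $p \in A$ by (F1), and the flags would not be fresh. So $s \notin A$. If neither edge were fresh, both would then lie in $B$, and (F1) would give $p \in B$. This proves the claim. Pay for the second flag from the flag fund of a fresh edge among $cs$ and $c's$.

\medskip
\textbf{Step 2}: Fresh flags $(p,c,s)$ with $p \in A \cap B$.

Here the edge $cs$ is fresh. If $c \notin A \cap B$, pay from the curve fund of $cs$. Let $j(c)$ be the number of points of $A \cap B$ adjacent to $c$. Then $j(c) \leq 13$ by (F2), applied to whichever of $A$ and $B$ omits $c$. So this fund pays at most $j(c) \leq 13$ tokens.

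If $c \in A \cap B$, then $s$ is new, so $ps$ is fresh and $c <_{A} s$. For given $p$ and $s$, there are therefore at most two such flags. Pay for one with the token on $ps$ and for the other, if it exists, from the flag fund of its curve--surface edge.

We check that the flag funds suffice. Every payment from a flag fund in Steps 1 and 2 involves a surface $s$, one of the two orders, and a point which forms a flag with $s$ and each of the two curves adjacent to $s$ that precede it in that order. By (A2), the surface and the order determine the point, and that point causes only one such payment at $s$. So at most two tokens in all are drawn from the flag funds of the edges at $s$.

\medskip
\textbf{Step 3}: New points.

Let $p$ be a new point, so Step 1 treated $p$ using $<_{A}$. Let $L$ be the graph induced on the curves and surfaces of $G$ which are adjacent to $p$. The edges of $L$ correspond to the flags of $G$ at $p$. Choose a founding edge $pc_{1}$, and let $v$ be the $<_{A}$-least vertex in the connected component of $c_{1}$ in $L$. Then $v$ is the top of no flag at $p$. So Step 1 did not spend the flag token on $pv$, if $v$ is a curve, or the only token on $pv$, if $v$ is a surface. Pay for $p$ with this token and the spare tokens on its two founding edges.

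\medskip
\textbf{Step 4}: New surfaces.

A new surface was added as part of a confined set, so it is adjacent to at least three curves of $G$. The corresponding edges are fresh, and their surface funds pay for it, since $3 \cdot 9 = 27$.

\medskip
\textbf{Step 5}: New curves.

Let $c$ be a new curve, let $l$ be the number of surfaces of $G$ adjacent to it, and let $j = j(c) \leq 13$. All edges of $G$ at $c$ are fresh. The curve funds at $c$ still hold at least $l(14 - j)$ tokens, and the $2j$ tokens on the edges from $c$ to points of $A \cap B$ are unspent. If $l \geq 2$, this gives at least $28$ tokens.

If $l \leq 1$, then $c$ was not added as part of a confined set. So it was adjacent to at least $14$ points which were present before it was added, and at least $14 - j$ of these lie outside $A \cap B$. For such a point $p$, the edge $pc$ is not a founding edge, so its spare token is unspent. If $l = 1$, we now have at least $(14 - j) + 2j + (14 - j) = 28$ tokens.

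If $l = 0$, the flag token on each such edge $pc$ is unspent as well. It was not used in Step 1, as no flag of $G$ contains $c$. It was not used in Step 3, as $c$ would be an isolated vertex of $L$ different from $c_{1}$. So we have at least $2j + 2(14 - j) = 28$ tokens. In each case $c$ is paid for by edges at $c$, and no edge is at two curves.

\medskip
This proves the inequality. One token remains on every fresh curve--surface edge. The spare token also remains on every point--curve edge between $A \setminus B$ and $B \setminus A$, since spare tokens were spent only on edges with a new endpoint. If equality holds, there are no edges of these two sorts, which gives (1). A set confined over $AB$ would be contained in $G$ and would produce a fresh curve--surface edge, which gives (2).
\end{proof}

\section{Amalgamation}\label{amalgsection}

\subsection{Closed sets}

\begin{defn}
A finite subset $A$ of a configuration $D$ is \emph{closed} in $D$, written $A \leq D$, if $A$ is full in $D$ and $\delta(B) > \delta(A)$ for every finite full $B \subseteq D$ which properly contains $A$.
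\end{defn}

\begin{lem}\label{closed}
Suppose $D$ is admissible.
\begin{enumerate}
\item If $A \leq D$ and $B$ is full in $D$, then $A \cap B \leq B$.
\item If $A \leq B \leq D$, then $A \leq D$. The intersection of two closed sets is closed.
\item Every $X \subseteq D$ is contained in a least closed set $\cl(X)$. The number $d(X) = \delta(\cl(X))$ is the least value of $\delta$ on the full sets containing $X$. If $X \subseteq B \leq D$, then $\cl(X)$ and $d(X)$ are the same in $B$ as in $D$.
\item The function $d$ is monotone and submodular, and $d(v) \leq \operatorname{weight}(v)$ for every vertex $v$.
\item If $A \leq D$ and $c \notin A$ is a curve, then there is at most one flag $(p,c,s)$ with $p,s \in A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $A \cap B$ is full in $B$. Suppose $B'$ is full in $B$ and properly contains $A \cap B$. Then $B'$ is full in $D$, $B' \not\subseteq A$, and $A \cap B' = A \cap B$. By Proposition \ref{submod},
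\[
\delta(B') - \delta(A \cap B) \geq \delta(\langle AB' \rangle) - \delta(A) > 0.
\]

(2) The set $A$ is full in $D$. If $S \supsetneq A$ is full in $D$, then $\delta(S) \geq \delta(S \cap B)$ by (1), and $\delta(S \cap B) \geq \delta(A)$ since $A \leq B$. Equality in both would give $S = S \cap B = A$. The second assertion follows from the first and (1).

(3) Among the full sets containing $X$ on which $\delta$ is least, choose a maximal one $S$. It is closed. If $X \subseteq A \leq D$, then $A \cap S$ is a full set containing $X$ and $A \cap S \leq S$, so $A \cap S = S$ by minimality of $\delta(S)$. Thus $S = \cl(X)$. The last assertion follows from (1) and (2).

(4) Monotonicity follows from (3), and so does the bound on $d(v)$, since $\{v\}$ is full by (A1). For $A = \cl(X)$ and $B = \cl(Y)$, we have
\[
d(XY) \leq \delta(\langle AB \rangle) \leq \delta(A) + \delta(B) - \delta(A \cap B) \leq d(X) + d(Y) - d(X \cap Y).
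\]

(5) By (F3), $c$ is adjacent to at most one surface of $A$. Suppose $(p,c,s)$ and $(p',c,s)$ are distinct flags with $p,p',s \in A$. The set $B = \{p,p',c,s\}$ satisfies (F1) and (F2) trivially, and it satisfies (F3) because $\{c,s\}$ is full. But
\[
\delta(B) - \delta(A \cap B) = 28 - 26 - 2 - 2 + 2 = 0,
\]
contradicting (1).
\end{proof}

\begin{defn}
Let $\K$ be the class of admissible configurations $D$ such that $|A| < 3^{\delta(A)}$ for every full $A \subseteq D$.
\end{defn}

A full subset of a member of $\K$ is in $\K$. If $D \in \K$, then $\delta$ is positive on the non-empty full subsets of $D$, so $\emptyset \leq D$. By Lemma \ref{closed}(4), for every $X \subseteq D$ we get
\begin{equation}\label{bound}
d(X) \leq 28|X| \qquad \text{and} \qquad |\cl(X)| < 3^{28|X|}.
\end{equation}

\subsection{Independent amalgams}

The following proposition gives both the amalgamation property and the independence theorem. We write $D_{ij}$ and $D_{ji}$ interchangeably.

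\begin{prop}[Amalgamation]\label{amalg}
Suppose $D_{12}, D_{13}, D_{23} \in \K$ agree on their intersections. For $\{i,j,k\} = \{1,2,3\}$, put $A_{i} = D_{ij} \cap D_{ik}$, and put $A_{0} = D_{12} \cap D_{13} \cap D_{23}$. Assume that for all $i \neq j$ we have $A_{i} \leq D_{ij}$ and, computing in $D_{ij}$,
\[
d(A_{i}A_{j}) = \delta(A_{i}) + \delta(A_{j}) - \delta(A_{0}).
\]
Let $D = D_{12} \cup D_{13} \cup D_{23}$, with no further edges. Then $D \in \K$, each $D_{ij}$ is closed in $D$, and in $D$ we have
\[
d(D_{12}A_{3}) = \delta(D_{12}) + \delta(A_{3}) - \delta(A_{0}).
\]
\end{prop}

\begin{proof}
Call the sets $D_{ij}$ \emph{pieces}. We have $A_{i} \cap A_{j} = A_{0} \leq D_{ij}$. Since $d(A_{i}A_{j}) \leq \delta(\langle A_{i}A_{j} \rangle)$, equality holds in Proposition \ref{submod} for $A_{i}$ and $A_{j}$ in $D_{ij}$. Therefore:
\begin{enumerate}[(a)]
\item no edge between $A_{i} \setminus A_{0}$ and $A_{j} \setminus A_{0}$ has a curve as an endpoint;
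\item no subset of $D_{ij}$ is confined over $A_{i}A_{j}$.
\end{enumerate}
A vertex outside $A_{1}A_{2}A_{3}$ lies in only one piece, and that piece contains all of its neighbours. Together with (a), this gives:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item for each $v \in D \setminus D_{12}$ there is $i \in \{1,2\}$ such that $v \in D_{i3} \setminus A_{i}$, and every $w \in D_{12}$ adjacent to $v$ lies in $A_{i}$, provided one of $v,w$ is a curve.
\end{enumerate}
Indeed, if $v \notin A_{3}$, use the only piece containing $v$. If $v \in A_{3} \setminus A_{0}$, then every such $w$ lies in $A_{0}$. The hypotheses are symmetric in the indices, so whatever we prove about $D_{12}$ holds for every piece.

\medskip
\textbf{Claim 1}: Every flag of $D$ is contained in a piece.

\emph{Proof of claim}: This is clear if some vertex of the flag $(p,c,s)$ is outside $A_{1}A_{2}A_{3}$, so suppose none is. If $c \in A_{0}$, take a piece containing the edge $ps$. If $c \in A_{i} \setminus A_{0}$, then $p,s \in A_{i}$ by (a). \qed

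\medskip
\textbf{Claim 2}: $D_{12}$ is full in $D$.

\emph{Proof of claim}: Conditions (F1) and (F2) follow from (c), as $A_{i}$ is full in $D_{i3}$. Suppose $W$ is confined over $D_{12}$. For $i \in \{1,2\}$, the vertices of $W \cap (D_{i3} \setminus A_{3})$ have all their neighbours in $D_{i3}$. So this set is either empty or confined over $A_{i}A_{3}$, and by (b) it is empty. Hence $W \subseteq A_{3} \setminus A_{0}$. By (a), $W$ is then confined over $A_{0}$, contradicting $A_{0} \leq D_{13}$. \qed

\medskip
\textbf{Claim 3}: Suppose $S \supseteq D_{12}$ is full in $D$. Then $\delta(S) - \delta(D_{12}) \geq \delta(S \cap A_{3}) - \delta(A_{0})$, and $\delta(S) > \delta(D_{12})$ unless $S = D_{12}$.

\emph{Proof of claim}: Put $t = \delta(S \cap A_{3}) - \delta(A_{0})$ and $t_{i} = \delta(S \cap D_{i3}) - \delta(A_{i})$ for $i \in \{1,2\}$. Every vertex, edge and flag of $D$ lies in a piece, so inclusion--exclusion gives
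\[
\delta(S) - \delta(D_{12}) = t_{1} + t_{2} - t.
\]
The set $S \cap D_{i3}$ is full in $D_{i3}$ and contains $A_{i}$. Applying Proposition \ref{submod} to this set and $A_{3}$ inside $D_{i3}$, we get
\[
\delta(S \cap D_{i3}) + \delta(A_{3}) - \delta(S \cap A_{3}) \geq d(A_{i}A_{3}) = \delta(A_{i}) + \delta(A_{3}) - \delta(A_{0}),
\]
that is, $t_{i} \geq t$. Hence $\delta(S) - \delta(D_{12}) \geq \max(t_{1},t_{2}) \geq t$. If $S \neq D_{12}$, then $S \cap D_{i3} \neq A_{i}$ for some $i$, and $t_{i} > 0$ because $A_{i} \leq D_{i3}$. \qed

\medskip
By Claims 2 and 3, each piece is closed in $D$. We check that $D$ is admissible. Every vertex and every edge lies in a piece, so (A1) follows from Claim 2 and Lemma \ref{full}(2). Suppose $p,p',c,c',s$ violate (A2). By Claim 1, two of the four flags lie in the same piece, say $D_{12}$. If these two flags involve both curves, then $p,p' \in D_{12}$ by (F1). Otherwise they involve both points, so $p,p',s \in D_{12}$. In that case $c,c' \in D_{12}$, by (c) and Lemma \ref{closed}(5) applied to $A_{i} \leq D_{i3}$. Either way all five vertices lie in $D_{12}$, which is impossible.

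Now Lemma \ref{closed} applies to $D$. Let $S$ be full in $D$. If $S$ lies in a piece, then $|S| < 3^{\delta(S)}$. If not, then each $S \cap D_{ij}$ is a proper closed subset of $S$, so $\delta(S \cap D_{ij}) \leq \delta(S) - 1$. Hence
\[
|S| \leq |S \cap D_{12}| + |S \cap D_{13}| + |S \cap D_{23}| < 3 \cdot 3^{\delta(S) - 1} = 3^{\delta(S)}.
\]
Thus $D \in \K$. In the formula for $d(D_{12}A_{3})$, the inequality $\geq$ follows from Claim 3 and the inequality $\leq$ from Proposition \ref{submod}.
\end{proof}

\begin{cor}\label{free}
Suppose $B,C \in \K$ and $A = B \cap C$ is closed in both. Then $B \cup C$, with no further edges, is in $\K$, and $B$ and $C$ are closed in it.
\end{cor}

\begin{proof}
Apply Proposition \ref{amalg} with $D_{12} = B$, $D_{13} = C$ and $D_{23} = A$.
\end{proof}

\subsection{The generic model}

The class $\K$ has countably many isomorphism types, and $\emptyset$ is closed in each of its members. By Corollary \ref{free} and the usual Fra\"iss\'e argument, there is a chain $D_{0} \leq D_{1} \leq \cdots$ in $\K$ whose union $\M$ has the following \emph{extension property}: if $A \leq \M$ and $A \leq B \in \K$, then $B$ embeds over $A$ onto a closed subset of $\M$. Note that a finite set is closed in $\M$ if and only if it is closed in some, equivalently every, $D_{n}$ containing it. So $\cl(X)$ and $d(X)$ are well defined for finite $X \subseteq \M$, and they are respected by automorphisms. From now on, $T = \operatorname{Th}(\M)$.

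\begin{prop}\label{generic}
Every isomorphism between closed subsets of $\M$ extends to an automorphism. The theory $T$ is $\omega$-categorical, and $\cl(X) = \acl(X)$ for all finite $X \subseteq \M$.
\end{prop}

\begin{proof}
The first assertion follows from the extension property by back and forth. By \eqref{bound}, the closures of $n$-tuples fall into finitely many isomorphism types. So there are finitely many orbits on $\M^{n}$, and $T$ is $\omega$-categorical. The set $\cl(X)$ is finite and invariant over $X$, so it is contained in $\acl(X)$. If $v \notin \cl(X)$, use Corollary \ref{free} to amalgamate $n$ copies of $\cl(Xv)$ over $\cl(X)$. Embedding the result in $\M$ gives $n$ distinct conjugates of $v$ over $X$. As $n$ is arbitrary, $v \notin \acl(X)$.
\end{proof}

Let $\mathbb{M} \models T$ be a monster model. Every finite tuple of $\mathbb{M}$ is conjugate to a tuple of $\M$, so $\cl$, $d$ and the extension property transfer to $\mathbb{M}$. By $\omega$-categoricity, $d(x) = n$ is a $\emptyset$-definable condition on a finite tuple $x$.

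\section{Kim-independence}\label{kimsection}

\subsection{A criterion for simplicity}

We recall what we need from \cite{KR20}. In this subsection the theory is arbitrary. A formula $\varphi(x;b)$ \emph{Kim-divides} over a model $M$ if $\{\varphi(x;b_{i}) : i < \omega\}$ is inconsistent for a Morley sequence $(b_{i})_{i < \omega}$ over $M$ in some global $M$-invariant extension of $\tp(b/M)$. One writes $a \ind^{K}_{M} b$ if $\tp(a/Mb)$ implies no finite disjunction of formulas which Kim-divide over $M$. We write $\ind$, with no superscript, for non-forking independence.

\begin{fact}\cite[Theorem 9.1]{KR20}, building on \cite{CR16}.\label{criterion}
Suppose $\ind^{*}$ is an automorphism-invariant ternary relation on small sets with the following properties over every model $M$.
\begin{enumerate}
\item Strong finite character: if $a \nind^{*}_{M} b$, then some formula in $\tp(a/Mb)$ is satisfied only by tuples $a'$ with $a' \nind^{*}_{M} b$.
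\item Existence: $a \ind^{*}_{M} M$.
\item Monotonicity: if $aa' \ind^{*}_{M} bb'$, then $a \ind^{*}_{M} b$.
\item Symmetry: if $a \ind^{*}_{M} b$, then $b \ind^{*}_{M} a$.
\item The independence theorem: if $a \equiv_{M} a'$, $a \ind^{*}_{M} b$, $a' \ind^{*}_{M} c$ and $b \ind^{*}_{M} c$, then some $a''$ satisfies $a'' \equiv_{Mb} a$, $a'' \equiv_{Mc} a'$ and $a'' \ind^{*}_{M} bc$.
\end{enumerate}
Then the theory is NSOP$_{1}$, and $a \ind^{*}_{M} b$ implies $a \ind^{K}_{M} b$.
\end{fact}

\begin{fact}\label{kimfacts}
\begin{enumerate}
\item \cite[Lemma 3.18]{KR20} If $a \ind^{K}_{M} b$ and $q \supseteq \tp(b/M)$ is a global $M$-invariant type, then some Morley sequence in $q$ over $M$ which starts with $b$ is $Ma$-indiscernible.
\item \cite[Proposition 8.8]{KR20} An NSOP$_{1}$ theory is simple if and only if $a \ind^{K}_{M} Nb$ implies $a \ind^{K}_{N} b$ for all models $M \prec N$.
\item \cite[Proposition 8.4]{KR20} In a simple theory, $\ind^{K}$ and $\ind$ agree over models.
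\end{enumerate}
\end{fact}

\subsection{Kim-independence in the generic model}

For finite $a$ and $C$ in $\mathbb{M}$, put $d(a/C) = d(aC) - d(C)$. By submodularity, this non-negative integer can only decrease as $C$ grows. For arbitrary $C$, let $d(a/C)$ be the least value of $d(a/C_{0})$ for finite $C_{0} \subseteq C$. Then
\begin{equation}\label{additive}
d(ab/C) = d(a/Cb) + d(b/C),
\end{equation}
and $d(a/C) = 0$ if and only if $a \subseteq \acl(C)$.

\begin{defn}
Write $A \ind^{*}_{C} B$ if $d(a/CB) = d(a/C)$ for all finite $a \subseteq A$.
\end{defn}

By \eqref{additive}, this holds if and only if $d(ab/C) = d(a/C) + d(b/C)$ for all finite $a \subseteq A$ and $b \subseteq B$. So $\ind^{*}$ is symmetric. It is clearly invariant and satisfies existence and monotonicity. If $a$ is finite, then by \eqref{additive} the single equation $d(a/CB) = d(a/C)$ already implies $a \ind^{*}_{C} B$.

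\begin{lem}\label{sfc}
The relation $\ind^{*}$ has strong finite character. If $\tp(a/Mb)$ is finitely satisfiable in the model $M$, then $a \ind^{*}_{M} b$.
\end{lem}

\begin{proof}
Suppose $a \nind^{*}_{M} b$. By symmetry, there are finite $a_{0} \subseteq a$, $b_{0} \subseteq b$ and $m \subseteq M$ with $d(b_{0}/ma_{0}) < d(b_{0}/M)$. The formula expressing $d(b_{0}/mx) < d(b_{0}/M)$, where the right-hand side is a fixed integer, is as required. No tuple from $M$ satisfies this formula, which gives the second assertion.
\end{proof}

\begin{lem}\label{it}
The relation $\ind^{*}$ satisfies the independence theorem over models.
\end{lem}

\begin{proof}
Let $M,a,a',b,c$ be as in Fact \ref{criterion}(5). It is enough to realize the partial type consisting of $\tp(a/Mb)$, $\tp(a'/Mc)$, and the formulas $d(x_{0}/Y) \geq d(a_{0}/M)$. Here $a_{0}$ ranges over the finite subtuples of $a$, $x_{0}$ is the corresponding tuple of variables, and $Y$ ranges over the finite subsets of $Mbc$. By compactness, we may assume $a,a',b,c$ are finite and consider only the formulas over $Cbc$, for a finite closed $C \subseteq M$. Enlarging $C$, we may assume $d(a/C) = d(a/M)$ and $d(b/C) = d(b/M)$. Then
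\[
d(a/C) \geq d(a/Cb) \geq d(a/Mb) = d(a/M) = d(a/C),
\]
so $a \ind^{*}_{C} b$. Likewise $a' \ind^{*}_{C} c$ and $b \ind^{*}_{C} c$.

Put $A_{1} = \cl(Cb)$, $A_{2} = \cl(Cc)$, $A_{3} = \cl(Ca)$ and $A'_{3} = \cl(Ca')$. We have $d(A_{1}A_{2}) = \delta(A_{1}) + \delta(A_{2}) - \delta(C)$. By submodularity $\delta(A_{1} \cap A_{2}) \leq \delta(C)$, so $A_{1} \cap A_{2} = C$ as $C$ is closed. The same applies to the pairs $A_{1},A_{3}$ and $A_{2},A'_{3}$.

Let $D_{12} = \cl(A_{1}A_{2})$, let $D_{13}$ be a copy of $\cl(A_{1}A_{3})$ over $A_{1}$, and let $D_{23}$ be a copy of $\cl(A_{2}A'_{3})$ over $A_{2}$. Identify the copies of $A_{3}$ and $A'_{3}$ along an elementary map which fixes $C$ and sends $a$ to $a'$, and make no other identifications. Proposition \ref{amalg} applies with $A_{0} = C$. Embed the resulting $D$ over $D_{12}$ onto a closed subset of $\mathbb{M}$, and let $a''$ be the image of the copy of $a$. The images of $D_{13}$ and $D_{23}$ are closed, so $a'' \equiv_{Cb} a$ and $a'' \equiv_{Cc} a'$ by Proposition \ref{generic}. Finally,
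\[
d(a''/Cbc) = \delta(A_{3}) - \delta(C) = d(a''/C),
\]
so $a'' \ind^{*}_{C} bc$. Hence $d(a''_{0}/Y) \geq d(a_{0}/C) \geq d(a_{0}/M)$ for all $a_{0} \subseteq a$ and $Y \subseteq Cbc$.
\end{proof}

\begin{thm}\label{simple}
The theory $T$ is simple. Over models, $\ind^{*}$, $\ind^{K}$ and $\ind$ coincide.
\end{thm}

\begin{proof}
By Lemmas \ref{sfc} and \ref{it} and Fact \ref{criterion}, $T$ is NSOP$_{1}$ and $\ind^{*}$ implies $\ind^{K}$ over models. Conversely, suppose $a \ind^{K}_{M} b$, where we may assume $a$ and $b$ are finite. By Fact \ref{kimfacts}(1), there is an $Ma$-indiscernible Morley sequence $(b_{i})_{i < \omega}$ with $b_{0} = b$ in a global type finitely satisfiable in $M$. By Lemma \ref{sfc}, $b_{i} \ind^{*}_{M} b_{<i}$ for all $i$. So for every $n$,
\[
n \cdot d(b/M) = d(b_{<n}/M) \leq d(a/M) + d(b_{<n}/Ma) \leq d(a/M) + n \cdot d(b/Ma).
\]
It follows that $d(b/Ma) = d(b/M)$, so $a \ind^{*}_{M} b$.

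Thus $\ind^{K} = \ind^{*}$ over models. If $M \prec N$ and $a \ind^{*}_{M} Nb$, then for finite $a_{0} \subseteq a$ we have $d(a_{0}/M) \geq d(a_{0}/N) \geq d(a_{0}/Nb) = d(a_{0}/M)$, so $a \ind^{*}_{N} b$. The theorem now follows from Fact \ref{kimfacts}(2) and (3).
\end{proof}

\begin{rem}
One could instead verify extension and local character for $\ind^{*}$ and use the Kim--Pillay theorem \cite{KP97}. The route through Kim-independence needs neither.
\end{rem}

\section{Forking and the Order Property}\label{opsection}

\subsection{A theory of rank one}

Let $Z$ be the set of coordinates of $\mathbb{M}$, with a predicate for each subset of $Z^{n}$ which is $\emptyset$-definable in $\mathbb{M}$. Let $T_{Z}$ be the theory of this structure. The structure $Z$ is a monster model of $T_{Z}$, and two tuples from $Z$ have the same type in $T_{Z}$ if and only if they have the same type in $T$.

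\begin{prop}\label{rankone}
The theory $T_{Z}$ is $\omega$-categorical and supersimple of SU-rank $1$. For every finite tuple $a$ from $Z$ and every small $C \subseteq Z$, we have $\SU(a/C) = d(a/C)$ in $T_{Z}$.
\end{prop}

\begin{proof}
The set $Z$ is infinite, and $T_{Z}$ is $\omega$-categorical and simple because $T$ is. For $z \in Z$ and any small $C \subseteq \mathbb{M}$, we have $d(z/C) \leq 1$, with equality if and only if $z \notin \acl(C)$.

Suppose $\varphi(x,c)$ is a formula of $T_{Z}$ in a single variable $x$ with infinitely many solutions. We claim that it does not divide over $\emptyset$. If it did, a sequence witnessing this would be indiscernible in $T$, hence indiscernible over some model $M$ of $T$. So $\varphi(x,c)$ would divide over $M$ in $T$. But it has a solution $z \notin \acl(Mc)$, and then $d(z/Mc) = 1 = d(z/M)$, so $z \ind_{M} c$ by Theorem \ref{simple}. This proves the claim.

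So in $T_{Z}$ a $1$-type which forks over some set is algebraic. Hence $T_{Z}$ is supersimple of SU-rank $1$, and $\SU(z/C) = d(z/C)$ for $z \in Z$. The statement for tuples follows from \eqref{additive} and the additivity of finite SU-rank.
\end{proof}

In particular, for finite tuples $a,b$ in $T_{Z}$, we have $a \ind b$ if and only if $d(ab) = d(a) + d(b)$.

\subsection{A random graph along a curve}

\begin{lem}\label{curve}
Let $n < \omega$ and $\Gamma \subseteq n \times n$. There are $a_{i} \in Z^{3}$ and $b_{j} \in Z^{27}$, for $i,j < n$, such that $d(a_{i}) = 3$, $d(b_{j}) = 27$, and
\[
d(a_{i}b_{j}) = \begin{cases} 29 & \text{if } (i,j) \in \Gamma, \\ 30 & \text{otherwise.} \end{cases}
\]
\end{lem}

\begin{proof}
Define a configuration $H$ as follows. It has one curve $c$, together with points $p_{i}$ and surfaces $s_{j}$, for $i,j < n$, all adjacent to $c$. The point $p_{i}$ is adjacent to $s_{j}$ if and only if $(i,j) \in \Gamma$. For each $i$ there is a tuple $a_{i}$ of $3$ coordinates adjacent only to $p_{i}$, and for each $j$ there is a tuple $b_{j}$ of $27$ coordinates adjacent only to $s_{j}$. All of these coordinates are distinct.

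As $H$ has only one curve, (A2) holds, and the only set which can be confined over any subset is $\{c\}$. It follows that $A \subseteq H$ is full if and only if either $c \in A$, or $A$ has at most one surface and at most $13$ points. In particular, (A1) holds.

Let $A$ be full, with $u$ points and $v$ surfaces. Let $k$ be the number of coordinates in $A$ whose unique neighbour is not in $A$. The other coordinates in $A$ contribute nothing to $\delta(A)$. If $c \in A$, every point--surface edge of $A$ lies in exactly one flag, so
\begin{equation}\label{with}
\delta(A) = 28 + u + v + k.
\end{equation}
In this case $|A| \leq 28\,\delta(A) < 3^{\delta(A)}$, since $\delta(A) \geq 28$. If $c \notin A$, then $v \leq 1$, so the number $e$ of point--surface edges of $A$ is at most $u$, and
\begin{equation}\label{without}
\delta(A) = 3u - e + 27v + k \geq 2u + 27v + k.
\end{equation}
In this case $|A| \leq 4u + 28v + k \leq 2\,\delta(A) < 3^{\delta(A)}$. Thus $H \in \K$, and we may assume $H \leq \mathbb{M}$.

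It remains to minimize $\delta$ over the full sets containing the given tuples. A full set containing $a_{i}$ either contains $p_{i}$ or has $3$ coordinates from $a_{i}$ counted by $k$. A full set containing $b_{j}$ either contains $s_{j}$ or has $27$ coordinates from $b_{j}$ counted by $k$. From \eqref{with} and \eqref{without} we read off $d(a_{i}) = 3$ and $d(b_{j}) = 27$.

Now let $A \supseteq a_{i}b_{j}$ be full. If $c \in A$, then $\delta(A) \geq 30$ by \eqref{with}. Suppose $c \notin A$, and use \eqref{without}. If $A$ has no surface, then $\delta(A) \geq 3 + 27$. If its surface is not $s_{j}$, then $\delta(A) \geq 27 + 27$. If its surface is $s_{j}$, then $\delta(A) \geq 27 + 2$, and $\delta(A) \geq 27 + 3$ unless $(i,j) \in \Gamma$. The full set $a_{i}b_{j}p_{i}s_{j}$ attains the claimed value in both cases.
\end{proof}

An order property for the forking relation rules out stable formulas in every form of the conjecture. The following argument is routine, and we include it to cover the version over models.

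\begin{lem}\label{transfer}
Suppose that, in a countable simple theory, there is an indiscernible sequence $(a_{i},b_{i})_{i < \omega}$ of finite tuples such that $a_{i} \nind b_{j}$ if and only if $i < j$.
\begin{enumerate}
\item If $\psi(x,b_{1}) \in \tp(a_{0}/b_{1})$ forks over $\emptyset$, then $\psi(x,y)$ is unstable.
\item There are models $M \prec N$ and a tuple $a$ such that $\tp(a/N)$ forks over $M$, and such that $\psi(x,y) \in L(M)$ is unstable whenever $\psi(x,n) \in \tp(a/N)$ forks over $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By indiscernibility, $\psi(a_{i},b_{j})$ holds for $i < j$, and each $\psi(x,b_{j})$ forks over $\emptyset$. For $i \geq j$ we have $a_{i} \ind b_{j}$, so $\psi(a_{i},b_{j})$ fails.

(2) Stretch the sequence to length $\kappa = \beth_{2}^{+}$, and choose a countable model $M$ independent from it. For each $j < \kappa$, choose a countable model $N_{j} \supseteq Mb_{j}$, enumerated in order type $\omega$, with $N_{j} \ind_{Mb_{j}} (a_{i})_{i < \kappa}$. By transitivity,
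\[
a_{i} \ind_{M} N_{j} \iff a_{i} \ind_{M} b_{j} \iff a_{i} \ind b_{j}.
\]
By the Erd\H{o}s--Rado theorem, after passing to a subsequence of length $\omega$, we may assume $\tp(a_{i}N_{j}/M)$ is the same for all $i < j$. Put $a = a_{0}$ and $N = N_{1}$. Suppose $\psi(x,n) \in \tp(a/N)$ forks over $M$, and for $j \geq 1$ let $n_{j}$ be the tuple from $N_{j}$ corresponding to $n$. As in (1), $\psi(a_{i},n_{j})$ holds if and only if $i < j$.
\end{proof}

\section{The Main Theorem}\label{mainsection}

We can now put the pieces together.

\begin{thm}\label{main}
There is a complete theory with the following properties.
\begin{enumerate}
\item It is $\omega$-categorical and supersimple of SU-rank $1$.
\item The forking relation is unstable: there is an indiscernible sequence $(a_{i},b_{i})_{i < \omega}$ with $\SU(a_{i}) = 3$ and $\SU(b_{i}) = 27$ such that $a_{i} \nind b_{j}$ if and only if $i < j$.
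\item Stable forking fails over $\emptyset$: the type $\tp(a_{0}/b_{1})$ forks over $\emptyset$, but no instance of a stable formula in it forks over $\emptyset$.
\item Stable forking fails over models: there are models $M \prec N$ and a type over $N$ which forks over $M$, such that no instance of a stable $L(M)$-formula in it forks over $M$.
\end{enumerate}
\end{thm}

\begin{proof}
The theory is $T_{Z}$.

(1) is Proposition \ref{rankone}.

(2) Apply Lemma \ref{curve} with $\Gamma = \{(i,j) : i < j\}$ and $n$ arbitrarily large. The values of $d$ are definable, so Ramsey's theorem and compactness give an indiscernible sequence with the same values of $d$. Conclude by Proposition \ref{rankone}.

(3) and (4) follow from (2) by Lemma \ref{transfer}.
\end{proof}

\begin{rem}
Brower \cite{Bro12} proves that forking over a fixed base between a type of SU-rank $2$ and a type of finite SU-rank is stable. So the number $3$ in Theorem \ref{main}(2) is the least possible.
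\end{rem}

\begin{rem}
In a theory without the strict order property, every unstable formula has the independence property \cite[Theorem II.4.7]{She90}. So `stable' may be replaced by `NIP' in Theorem \ref{main}(3) and (4). In particular, the dependent dividing property of \cite{Che14} can fail in an $\omega$-categorical theory of SU-rank $1$.
\end{rem}

Palac\'in remarked in \cite{Pal12} that the $\omega$-categorical simple theories known at the time were all CM-trivial, and that a substantial change to Hrushovski's construction seemed necessary to obtain others. The refund for flags is such a change.

\begin{cor}
There is an $\omega$-categorical supersimple theory of SU-rank $1$ which is not CM-trivial.
\end{cor}

\begin{proof}
An $\omega$-categorical supersimple CM-trivial theory has stable forking \cite[Corollary 4.4]{PW13}. Apply Theorem \ref{main}.
\end{proof}

The number $27$ is an artifact of the counting in Proposition \ref{submod}, and we do not claim that it is optimal.

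\begin{quest}
What is the least $n$ such that, in some supersimple theory of finite rank, forking between a type of SU-rank $3$ and a type of SU-rank $n$ is unstable?
\end{quest}

\end{document}
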